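# Improved convergence theorems for bubble clusters in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two almost-minimizing clusters in $\mathbb R^2$ or $\mathbb R^3$ which are close in $L^1$ differ by an ambient $C^{1,\alpha}$-diffeomorphism, with explicit rates and with constants that do not depend on the clusters. Such diffeomorphisms exist in every dimension near a bounded cluster whose singularities are modeled on regular simplices. The main tool is an $\varepsilon$-regularity theorem for the cone over the skeleton of a regular simplex of any dimension. We also prove that no other minimizing cone admits such a theorem, and that improved convergence without assumptions on the limit fails in every dimension $n\ge4$.

## 1. Introduction

### 1.1. Overview

An improved convergence theorem asserts that almost-minimizing clusters which converge in $L^1$ are eventually images of their limit under diffeomorphisms tending to the identity in $C^1$. Cicalese, Leonardi and Maggi [CLM] proved such a theorem in the plane, for bounded limits of class $C^{2,1}$. The purpose of this paper is to determine how far their statement extends.

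It holds with no assumption on the limit if and only if $n\le3$. In higher dimensions it holds when the singularities of the limit are *simplicial*, and simplicial cones are the only minimizing cones at which it holds.

### 1.2. Clusters and earlier results

A *cluster* $\mathcal E=\{E_i\}_{i=0}^N$ is a partition of $\mathbb R^n$, or of an open subset, into sets of locally finite perimeter. Its *chambers* $E_i$ may be empty. We set
$$P(\mathcal E;B)=\tfrac12\sum_iP(E_i;B),\qquad \mathrm d_B(\mathcal E,\mathcal F)=\tfrac12\sum_i|(E_i\Delta F_i)\cap B|,$$
and omit $B$ when $B=\mathbb R^n$. The cluster is *$\Lambda$-minimizing* in a ball $B$ if
$$P(\mathcal E;B')\le P(\mathcal F;B')+\Lambda\,\mathrm d(\mathcal E,\mathcal F)$$
whenever $\mathcal F$ agrees with $\mathcal E$ outside a compact subset of a ball $B'\Subset B$. It is *$(\Lambda,r_0)$-minimizing* if this holds in all balls of radius $r_0$. It is *bounded* if $\partial\mathcal E=\bigcup_i\partial E_i$ is bounded. A *minimizing cone* is a dilation-invariant cluster which is $0$-minimizing in every ball.

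By [CLM, Theorem 1.5], if $(\Lambda,r_0)$-minimizing planar clusters $\mathcal E_k$ converge to a bounded $C^{2,1}$-cluster $\mathcal E$, then there are diffeomorphisms $f_k:\partial\mathcal E\to\partial\mathcal E_k$, bounded in $C^{1,1}$, which tend to the identity in $C^1$. They are normal away from the singular set, and their tangential part is controlled by the displacement of the singular set. Leonardi and Maggi [LM] proved the analogue in $\mathbb R^3$, again for bounded $C^{2,1}$ limits, with an unspecified Hölder exponent. The $C^{2,1}$ assumption is a serious one there, since only $C^{1,\alpha}$ regularity is expected at tetrahedral points [CES]. In arbitrary dimension, Zhang [Zh] recently treated the case when the limit is a standard double bubble.

The results for $n\ge3$ rest on the local theory of Taylor [Ta] and David [Da] in $\mathbb R^3$, of Simon [Si] at triple junctions, and of Colombo, Edelen and Spolaor [CES], who also cover tetrahedral junctions in all dimensions. That theory does not reach points where five or more chambers meet, which already occur in the standard quadruple bubble in $\mathbb R^4$. In the negative direction, [CLM] notes that the Simons cone obstructs improved convergence in $\mathbb R^8$.

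### 1.3. An improved convergence theorem in arbitrary dimension

A *frame* of order $m\in\{0,\dots,n\}$ is a family $p=(p_i)_{i\in I}$ of points of $\mathbb R^n$, with $I\subset\{0,\dots,N\}$ and $\#I=m+1$, such that $\sum_ip_i=0$ and the vectors $p_{ij}=p_j-p_i$, $i\neq j$, have unit length. The *simplicial cone* $\mathcal K_p$ has chambers
$$K_i=\{x:p_i\cdot x>p_j\cdot x\ \text{ for all }j\in I\setminus\{i\}\},\qquad i\in I.$$
These cones are minimizing [LaM]. Orders $1$, $2$, $3$ give hyperplanes, triple junctions and tetrahedral junctions.

An almost-minimizing cluster is *simplicial* if it has a simplicial tangent cone at every point. This is automatic when $n\le3$. It also holds for all standard bubbles, which are locally conformal images of simplicial cones.

In section 3 we define exponents $\alpha_n\in(0,1]$, with
$$\alpha_2=1,\qquad \alpha_3=\frac{\pi}{\arccos(-1/3)}-1=0.644\ldots$$
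We call $\alpha$ *admissible* if $0<\alpha<\alpha_n$, or if $n=2$ and $\alpha=1$.

**Theorem 1.1** (Improved convergence). *Let $n\ge2$, let $\alpha$ be admissible, and let $\mathcal E$ be a $(\Lambda,r_0)$-minimizing cluster in $\mathbb R^n$. If $n\ge4$, assume that $\mathcal E$ is bounded and simplicial. Then there are $\delta_0,C_0>0$ with the following property.*

*If $\mathcal F$ is $(\Lambda,r_0)$-minimizing and $\delta=\mathrm d(\mathcal E,\mathcal F)\le\delta_0$, then there is a $C^{1,\alpha}$-diffeomorphism $g$ of $\mathbb R^n$ with $g(E_i)=F_i$ for every $i$, and*
$$\|g-\mathrm{Id}\|_{C^0}\le C_0\,\delta^{\frac{1+\alpha}{n+\alpha}},\qquad \|\nabla (g-\mathrm{Id})\|_{C^0}\le C_0\,\delta^{\frac{\alpha}{n+\alpha}},\qquad[\nabla g]_{C^{0,\alpha}}\le C_0.\tag{1.1}$$
*If $n\le3$, then $\delta_0$ and $C_0$ depend only on $N$, $\Lambda$, $r_0$ and $\alpha$.*

For $\#J\ge2$ we define the *strata* $S_J=S_J(\mathcal E)=\bigcap_{j\in J}\overline{E_j}$ and set $\operatorname{bd}S_J=\bigcup_{J'\supsetneq J}S_{J'}$. We shall see that the strata are $C^{1,\alpha}$-manifolds with corners. Norms on them are defined through tangential gradients. We write $U_\mu(S)$ for the $\mu$-neighborhood of $S$.

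**Theorem 1.2** (Almost-normal diffeomorphisms). *In the setting of Theorem 1.1, let $\pi_J$ be, for each $J$, a field of orthogonal projections on $S_J$ with $\|\pi_J\|_{C^{1,\alpha}}\le L_0$, which differs from the tangent projection by at most $1/2$ in operator norm. Let $\delta_0$ and $C_0$ depend also on $L_0$.*

*Then for every $\mu\in(0,1]$ with $\mu^{n+\alpha}\ge\delta$ there is a homeomorphism $f:\partial\mathcal E\to\partial\mathcal F$ which restricts to $C^{1,\alpha}$-diffeomorphisms $S_J(\mathcal E)\to S_J(\mathcal F)$ satisfying (1.1), and such that*
$$\pi_J(f-\mathrm{Id})=0\quad\text{on }S_J\setminus U_\mu(\operatorname{bd}S_J),$$
$$\|\pi_J(f-\mathrm{Id})\|_{C^1(S_J)}\le\frac{C_0}\mu\max_{J'\supsetneq J}\|f-\mathrm{Id}\|_{C^1(S_{J'})}.$$

Suitable fields $\pi_J$ always exist, by mollification. If $\mathcal E$ is of class $C^{2,1}$ one can take the tangent projections themselves, and Theorem 1.2 then contains [CLM, Theorem 1.5] and [LM, Theorem 1.3].

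**Remark.** In the plane the exponents $2/3$ and $1/3$ in (1.1) are optimal. Compare $E_1=\{x_2<0\}$ with $F_1=\{x_2<r^2\chi(x_1/r)\}$, where $\chi$ is a bump function. The normal to the graph, extended vertically, has divergence bounded independently of $r$, so these clusters are uniformly almost-minimizing. Here $\delta\sim r^3$, while $g$ must move a point by $cr^2$ and turn a tangent by $cr$. We do not claim that the rates are optimal for $n\ge3$.

### 1.4. The local theorem and its converse

The local form of Theorem 1.1 is the following statement, which appears to be new for cones of order at least four.

**Theorem 1.3** ($\varepsilon$-regularity). *Let $\alpha$ be admissible. There is $\kappa=\kappa(n,N,\alpha)>0$ such that for every $\tau>0$ there is $\varepsilon>0$ with the following property. If $\mathcal E$ is $\Lambda$-minimizing in $B_1$ and $\mathrm d_{B_1}(\mathcal E,\mathcal K_p)+\Lambda\le\varepsilon$ for some frame $p$, then $\mathcal E=\Phi^{-1}(\mathcal K_p)$ in $B_\kappa$, for a diffeomorphism $\Phi$ of $\mathbb R^n$ with $\|\Phi-\mathrm{Id}\|_{C^{1,\alpha}}\le\tau$.*

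Let $\theta(\mathcal E,x)=\lim_{r\to0}r^{1-n}P(\mathcal E;B_{x,r})$ denote the density.

**Theorem 1.4** (Characterization of simplicial cones). *For a minimizing cone $\mathcal K$ in $\mathbb R^n$ the following are equivalent.*

*(i) $\mathcal K$ is a simplicial cone.*

*(ii) Whenever $0$-minimizing clusters $\mathcal E_k$ converge to $\mathcal K$ in $L^1(B_1)$, there are $C^1$-diffeomorphisms $g_k$, tending to the identity in $C^1_{\rm loc}$, such that $\mathcal E_k=g_k(\mathcal K)$ in a fixed neighborhood of $0$ for large $k$.*

*(iii) For every such sequence there are $x_k\to0$ with $\theta(\mathcal E_k,x_k)\ge\theta(\mathcal K,0)$ for large $k$.*

**Theorem 1.5** (Failure in dimension four and higher). *For every $n\ge4$ there are a bounded cluster $\mathcal E$ in $\mathbb R^n$, with flat and spherical interfaces, and bounded $(\Lambda,r_0)$-minimizing clusters $\mathcal E_k$ with $\mathrm d(\mathcal E_k,\mathcal E)\to0$, such that no homeomorphisms $f_k:\partial\mathcal E\to\partial\mathcal E_k$ converge to the identity in $C^1(S_{ij}(\mathcal E))$ for all $i\neq j$.*

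Our negative results concern limits which are exactly conical near a point. We do not prove failure at every cluster having a non-simplicial tangent cone.

**Remark** (On the proofs). Theorem 1.3 follows De Giorgi's blow-up scheme. The excess is the defect in the paired calibration of Lawlor and Morgan [LaM], which is used as a tilt-excess in [FHLS]. The new points are an identity (Lemma 2.2) and a Poincaré inequality (Lemma 4.1), which together exclude concentration of the excess on all singular strata at once. The linearized problem is the one studied in [Si, CES] for orders two and three. For higher orders we use a Bochner argument, in the spirit of [MX]. The proof of Theorem 1.2 adapts the construction of [CLM, Theorem 3.1].

Theorem 1.4 is an analogue of the perturbation results of Hardt and Simon [HS] and of Colding and Minicozzi [CM]. It uses the averaging over inward fields and the convexity argument of Milman and Neeman [MN1], and the exterior cone of [EWW]. The penalization behind Theorem 1.5 is modeled on [CL].

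### 1.5. Organization of the paper

Section 2 collects preliminaries and section 3 treats the linearized problem. Theorem 1.3 is proved in section 4, Theorems 1.1 and 1.2 in section 5, and Theorems 1.4 and 1.5 in section 6.

## 2. Notation and preliminaries

### 2.1. Almost-minimizing clusters

We write $B_{x,r}$ for open balls and $B_r=B_{0,r}$. Chambers of almost-minimizing clusters are represented by open sets with $\partial E_i=\overline{\partial^*E_i}$. The *interface* $\mathcal E(i,j)=\partial^*E_i\cap\partial^*E_j$ has unit normal $\nu_{ij}$ pointing into $E_j$. A cluster *has labels in $I$* in a ball if no other chamber meets that ball. Integrals over hypersurfaces are taken with respect to $\mathcal H^{n-1}$. Unless otherwise stated, constants depend on $n$, $N$ and $\alpha$.

We use the following facts about $\Lambda$-minimizing clusters; see [CLM, section 4] and [Mag, Chapters 21, 28, 30].

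**(F1)** The interfaces cover $\mathcal H^{n-1}$-almost all of $\partial\mathcal E$. If $\Lambda r\le1$, then $P(\mathcal E;B_{x,r})\le Cr^{n-1}$, and $|E_i\cap B_{x,r}|\ge cr^n$ for $x\in\overline{E_i}$.

**(F2)** A sequence of $\Lambda_k$-minimizers with $\Lambda_k\to\Lambda$ subconverges in $L^1_{\rm loc}$ to a $\Lambda$-minimizer. The perimeter measures converge weakly. By (F1), the closures of the chambers converge locally in the Hausdorff sense.

**(F3)** Where the limit is a single flat interface, the approximating boundaries are eventually graphs over it, bounded in $C^{1,1/2}_{\rm loc}$ and tending to zero in $C^1_{\rm loc}$.

**(F4)** There is a normal field $H$ with $|H|\le\Lambda$ such that $\int_{\partial\mathcal E}(\operatorname{div}X-\nu\cdot\partial_\nu X)=\int_{\partial\mathcal E}H\cdot X$ for all $X\in C^1_c$.

**(F5)** The density exists, and blow-ups subconverge to minimizing cones with that density. If $\Lambda=0$, then $r^{1-n}P(\mathcal E;B_{x,r})$ is nondecreasing, and it is constant only for cones. If $n\le3$, every minimizing cone is simplicial ([Ta]; see [LM, Theorem 1.1]).

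### 2.2. Simplicial cones and the excess

For a frame of order $m$ one has $2p_i\cdot p_j=\delta_{ij}-\frac1{m+1}$. Hence, for $b\in\mathbb R^I$,
$$z=2\sum_hb_hp_h\qquad\text{satisfies}\qquad p_{ij}\cdot z=b_j-b_i,\quad|z|^2\le2|b|^2.\tag{2.1}$$
The strata of a translate $\mathcal K$ of $\mathcal K_p$ are denoted by $K_J$. The *faces* $K_{ij}$ are convex, and $K_{ij}\cap B_{x,r}$ contains an $(n-1)$-dimensional ball of radius $cr$ whenever $x\in K_{ij}$.

Let $\mathcal E$ have labels in $I$. On $\mathcal E(i,j)$, $i<j$, set $\nu=\nu_{ij}$, $\bar p=p_{ij}$ and $w=\nu-\bar p$. The *excess* is
$$\mathbf e(p,x,r)=r^{1-n}\int_{\partial\mathcal E\cap B_{x,r}}|w|^2,\qquad\mathbf e(x,r)=\min_p\mathbf e(p,x,r),$$
where the minimum is over frames indexed by $I$. The map $u=\sum_ip_i1_{E_i}$ satisfies
$$Du=\bar p\otimes\nu\ \mathcal H^{n-1}\llcorner\partial^*\mathcal E,\qquad|Du|-\operatorname{div}u=\tfrac12|w|^2\,\mathcal H^{n-1}\llcorner\partial^*\mathcal E.\tag{2.2}$$
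In particular the last measure passes to the limit in (F2).

**Lemma 2.1.** *(a) If $\mathcal K$ is a translate of $\mathcal K_p$ and $J\subset I$, then $\operatorname{dist}(x,K_J)\le C_1\max_{j\in J}\operatorname{dist}(x,K_j)$, where $C_1=\sqrt{2(n+1)}$.*

*(b) A cluster with labels in $I$ and $w=0$ in a ball coincides there with a translate of $\mathcal K_p$.*

*Proof.* (a) Take $\mathcal K=\mathcal K_p$. Let $b_j=\max_ip_i\cdot x-p_j\cdot x$ for $j\in J$, and $b_j=0$ otherwise. Then $b_j\le\operatorname{dist}(x,K_j)$, and $x+z\in K_J$ for $z$ as in (2.1).

(b) By (2.2), $Du$ is symmetric and nonnegative, so $u$ is the gradient of a convex function. This function has the form $\max_{i\in I}(p_i\cdot x+c_i)$, with $c_i$ very negative for the labels that do not occur. By (2.1), a translation makes the $c_i$ equal. ∎

**Lemma 2.2.** *If $\mathcal E$ is $\Lambda$-minimizing with labels in $I$ in a ball $B$, then*
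$$\int_{\partial\mathcal E}\Big(\tfrac12|w|^2\operatorname{div}X-\nu\cdot\partial_wX\Big)=\int_{\partial\mathcal E}H\cdot X\qquad\forall X\in C_c^\infty(B;\mathbb R^n).\tag{2.3}$$

*Proof.* The field $(\operatorname{div}X)p_i-\partial_{p_i}X$ is divergence free. Summing its fluxes out of $E_i$ over $i$ gives $\int_{\partial\mathcal E}\big((\operatorname{div}X)\,\bar p\cdot\nu-\nu\cdot\partial_{\bar p}X\big)=0$. Subtract this from (F4) and use $1-\bar p\cdot\nu=|w|^2/2$. ∎

### 2.3. Whitney's extension theorem

A *jet* on a set $S$ is a pair $W=(a,b)$ with $a:S\to\mathbb R$ and $b:S\to\mathbb R^n$. For $s>0$, let $\|W\|_s$ be the least $M$ such that, for $x,y\in S$,
$$|a|\le Ms^{1+\alpha},\qquad|b|\le Ms^\alpha,\qquad|b(x)-b(y)|\le M|x-y|^\alpha,$$
$$|a(y)-a(x)-b(x)\cdot(y-x)|\le M|x-y|^{1+\alpha}.$$
For a function $h$ we set $\|h\|_s=\|(h,\nabla h)\|_s$. By Whitney's theorem [St, Chapter VI, Theorem 4] and scaling, $W$ is the restriction of $(h,\nabla h)$ for some $h\in C^{1,\alpha}(\mathbb R^n)$ with $\|h\|_s\le C\|W\|_s$. The constant does not depend on $S$ or $s$.

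## 3. Jacobi fields on simplicial cones

Let $\mathcal K$ be a translate of $\mathcal K_p$, and let $Z$ be the union of the $K_J$ with $\#J=4$. Points of $K_{ijl}\setminus Z$ are *triple points*. A *compatible field* in a ball $B$ is a family $v_{ij}=-v_{ji}\in H^1(K_{ij}\cap B)$ whose traces satisfy $v_{ij}+v_{jl}+v_{li}=0$ on $K_{ijl}\cap B$. Integrals involving such fields are summed over the faces $i<j$.

We need a cutoff of $Z$. Let $d=\operatorname{dist}(\cdot,Z)$. Let $\eta_t$ equal $0$ for $d\le t^2$, equal $1$ for $d\ge t$, and be linear in $\log d$ in between. Then
$$\lim_{t\to0}\int\zeta^2|\nabla\eta_t|^2=0\qquad\text{for every }\zeta\in H^1(K_{ij})\text{ with bounded support}.\tag{3.1}$$
Indeed, $|\nabla\eta_t|\le2/(d|\log d|)$. By Lemma 2.1(a), on $K_{ij}$ the function $d$ is comparable to the distance from the faces of $K_{ij}$ of codimension two. The planar Hardy inequality $\int_{B_{1/2}}\zeta^2/(|x|\log|x|)^2\le C\|\zeta\|^2_{H^1(\mathbb R^2)}$ and dominated convergence now give (3.1).

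**Lemma 3.1.** *For a compatible field $v$ in $B$ the following are equivalent.*

*(a) $\int\nabla v\cdot\nabla(X\cdot\bar p)=0$ for all $X\in C^\infty_c(B;\mathbb R^n)$.*

*(b) Each $v_{ij}$ is harmonic and smooth up to the triple points, where the conormal derivatives of $v_{ij}$, $v_{jl}$, $v_{li}$ agree.*

*(c) $\int\nabla v\cdot\nabla\zeta=0$ for all compatible $\zeta$ with compact support in $B$.*

*Proof.* Assume (a). The $v_{ij}$ are clearly harmonic. Near a triple point use coordinates $(x',y)\in\mathbb R^2\times\mathbb R^{n-2}$, and identify each of the three faces with $\{(s,y):s=|x'|\ge0\}$. Test with $X=\zeta(|x'|,y)\,b$, where $b\in\mathbb R^2$ and $\zeta$ is independent of $s$ near $s=0$. Such $\zeta$ are dense in $H^1$, and $(b\cdot p_{ij},b\cdot p_{jl},b\cdot p_{li})$ is an arbitrary triple with sum zero. So the differences of $v_{ij},v_{jl},v_{li}$ satisfy the Neumann condition. Their sum satisfies the Dirichlet condition, and (b) follows by reflection.

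If (b) holds, integration by parts gives $\int\nabla v\cdot\nabla(\eta_t\zeta)=0$, and (3.1) gives (c). Finally, (a) is a special case of (c). ∎

Such fields are called *Jacobi fields*. If $A$ is a skew-symmetric matrix, then $v_{ij}=Ap_{ij}\cdot x$ is a Jacobi field on $\mathcal K_p$, by (b). We call it a *rotation*.

Let $n\ge3$. The Dirichlet form on compatible fields on $\partial\mathcal K_p\cap\mathbb S^{n-1}$ has discrete spectrum, by Rellich's theorem. Write the eigenvalues as $\gamma_k(\gamma_k+n-3)$, with *degrees* $\gamma_k\ge0$ and orthonormal eigenfields $\varphi_k$. The fields $|x|^{\gamma_k}\varphi_k(x/|x|)$ are Jacobi fields, and their gradients are orthogonal in every $B_r$. Every Jacobi field in $B_r$ is a series in them. Indeed, by (c) its Fourier coefficients solve Euler equations, whose second solutions have infinite energy at the origin.

We let $\alpha_n$ be the largest number in $(0,1]$ such that no simplicial cone in $\mathbb R^n$ has a degree in $(1,1+\alpha_n)$. We set $\alpha_2=1$.

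**Proposition 3.2** (Linear decay). *Let $v$ be a Jacobi field in $B_{x,r}$, and let $D(x,s)=\min_A\int_{B_{x,s}}|\nabla v-A\bar p|^2$, the minimum being over skew-symmetric matrices. Then*
$$D(x,s)\le C\,(s/r)^{n-1+2\alpha_n}D(x,r)\qquad\forall s\le r.\tag{3.2}$$
*Moreover $\alpha_3=\pi/\arccos(-1/3)-1$.*

*Proof.* We argue by induction on the order $m$, the case $m=0$ being empty.

*Step one: linear Jacobi fields are rotations.* Let $v_{ij}=b_{ij}\cdot x$ with $b_{ij}\perp p_{ij}$. The vector $b_{ij}+b_{jl}+b_{li}$ has no component along $K_{ijl}$, by compatibility. Its remaining component vanishes because the conormal derivatives agree and the three conormals sum to zero. Hence $b_{ij}=Ap_{ij}$ for a linear map $A$ on the span $V$ of the frame. Since $Ap_{ij}\cdot p_{ij}=0$ for all $i,j$, polarization shows that $Ay\cdot y=0$ on $V$. So $A$ extends to a skew-symmetric matrix.

*Step two: a Jacobi field $v$ on $\mathcal K_p$ which is homogeneous of degree $\gamma\in(0,1]$ is linear.* If $m\le2$, homogeneous Jacobi fields are smooth up to the origin, so they are polynomials and all degrees are integers.

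Let $m\ge3$. By difference quotients and the Caccioppoli inequality, which follows from (c), the derivatives of $v$ along $V^\perp$ are Jacobi fields. They have degree $\gamma-1\le0$, so they are constant on each face. After subtracting a linear Jacobi field, $v$ is invariant along $V^\perp$, and we regard it as a field in $V=\mathbb R^m$.

If $m=3$, the link is the tetrahedral net, whose arcs have length $\ell=\arccos(-1/3)$. Let $h$ be the derivative of $v_{ij}$ along its arc, oriented so that $K_i$ lies on the left. Then $h\not\equiv0$ and $h''=-\gamma^2h$. By (b), $h$ is continuous at the four vertices. By compatibility, its outward derivatives sum to zero at each of them.

If $0<\gamma\ell<\pi$, the vertex values of $h$ therefore form an eigenvector of the adjacency matrix of the tetrahedron, with eigenvalue $3\cos\gamma\ell$. The eigenvalues are $3$ and $-1$, so $\gamma=1$. The degree $\gamma=\pi/\ell$ does occur: take $h=\pm\sin\gamma s$ with alternating signs on a cycle of four arcs, and $h=0$ on the other two. This gives the value of $\alpha_3$.

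Let now $m\ge4$. By the inductive hypothesis and Campanato's criterion on each face, $f=|\nabla v|^2$ is locally bounded away from the origin. On each face $\Delta f=2|\nabla^2v|^2$. At triple points, in the coordinates $(s,y)$ used above,
$$\tfrac12\partial_sf=-\partial_sv\,\Delta_yv+\nabla_yv\cdot\nabla_y\partial_sv .$$
This sums to zero over the three faces, since $\partial_sv$ is common to them and the traces sum to zero. Thus
$$2\int\zeta|\nabla^2v|^2=-\int\nabla\zeta\cdot\nabla f\tag{3.3}$$
for Lipschitz $\zeta$ compactly supported away from $Z$. Take $\zeta=\chi^2\eta_t^2$ with $\chi$ supported in an annulus. Young's inequality and (3.1) show that $\nabla^2v\in L^2$ on annuli. By (3.1) again, (3.3) then holds for smooth radial $\zeta\geq0$ supported in an annulus. As $f$ has degree $2\gamma-2$, it reads
$$\int\zeta|\nabla^2v|^2=(\gamma-1)(2\gamma+m-5)\int\zeta\,\frac f{|x|^2}.\tag{3.4}$$
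The radial derivative of $\nabla v$ alone gives $|\nabla^2v|^2\ge(\gamma-1)^2f/|x|^2$. Hence $(\gamma-1)(\gamma+m-4)\ge0$ unless $v=0$. This forces $\gamma=1$, and then $\nabla^2v=0$ by (3.4).

*Step three.* If $x\in K_I$ and $n\ge3$, expand $v$, minus an optimal rotation, in homogeneous fields. By steps one and two, the terms of degree less than $1+\alpha_n$ have gradient $A\bar p$. This gives (3.2) with $C=1$. If $x\in K_I$ and $n=2$, then $v$ is affine on each face and $D(x,s)=0$.

For general $x$, let $z\in K_I$ be nearest to $x$ and let $t=|x-z|$. For radii below $t/C_1$, the ball misses a chamber by Lemma 2.1(a), and the inductive hypothesis applies. For $t\le s\le r/4$ we use $B_{x,s}\subset B_{z,2s}\subset B_{z,r/2}\subset B_{x,r}$. For comparable radii (3.2) is trivial. Concatenating these ranges proves (3.2). ∎

## 4. Regularity near simplicial cones

We first control heights by the excess, then prove that the excess decays, and finally build charts.

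### 4.1. A Poincaré inequality on interfaces

**Lemma 4.1.** *Let $\mathcal E$ be $1$-minimizing with labels in $I$ in $B_8$, and let $G(x)=\sum_{k\ge0}2^{-k}\mathbf e(p,x,6\cdot2^{-k})^{1/2}$. Then*
$$|p_{ij}\cdot(x-y)|\le C\,(G(x)+G(y))\qquad\forall x,y\in S_{ij}\cap B_1.\tag{4.1}$$
*Moreover, with $q=2n/(n-1)$, there are constants $c_{ij}=-c_{ji}$ such that*
$$\|p_{ij}\cdot x-c_{ij}\|_{L^q(\mathcal E(i,j)\cap B_1)}\le C\,\mathbf e(p,0,8)^{1/2}.\tag{4.2}$$

*Proof.* Let $c(x,r)$ be a median of $z\mapsto p_{ij}\cdot z$ on $\mathcal E(i,j)\cap B_{x,r}$, and let $c(x,r)=p_{ij}\cdot x$ if this set is null. In both cases $|c(x,r)-p_{ij}\cdot x|\le r$. So (4.1) follows by summing the estimate
$$|c(x,r)-c(y,s)|\le Cr\,\mathbf e(p,x,3r)^{1/2},\tag{4.3}$$
which we prove for $x,y\in S_{ij}\cap B_1$, $|x-y|\le r\le2$ and $s\in\{r/2,r\}$.

Suppose (4.3) fails along a sequence with $C\to\infty$, and rescale so that $x=0$, $r=1$ and $p$ is fixed. The left side is at most $3$, so $\mathbf e_k=\mathbf e(p,0,3)\to0$. By (F2) and Lemma 2.1(b), the clusters subconverge to a translate $\mathcal K$ of $\mathcal K_p$, with $0$ and $y=\lim y_k$ in $K_{ij}$. By (F2) and (F3), the area measures of $\mathcal E_k(i,j)$ converge to that of $K_{ij}$.

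Choose a compact convex set $\omega$ in the relative interior of $K_{ij}\cap B_3$ which contains nine tenths of both $K_{ij}\cap B_1$ and $K_{ij}\cap B_{y,s}$. For large $k$, $\mathcal E_k(i,j)$ contains a graph over $\omega$. By the Poincaré inequality on $\omega$, its height is within $C\mathbf e_k^{1/2}$ of a constant in $L^2$. By Chebyshev's inequality, both medians are within $C\mathbf e_k^{1/2}$ of that constant. This is a contradiction.

Set $\mathbf e_0=\mathbf e(p,0,8)$. For $r\le6$, Fubini's theorem and (F1) give $\int_{\partial\mathcal E\cap B_1}\mathbf e(p,\cdot,r)\le C\mathbf e_0$, while $\mathbf e(p,\cdot,r)\le Cr^{1-n}\mathbf e_0$. Hence $\|\mathbf e(p,\cdot,r)^{1/2}\|_{L^q}\le Cr^{-1/q}\mathbf e_0^{1/2}$, and so $\|G\|_{L^q}\le C\mathbf e_0^{1/2}$. To get (4.2), take $c_{ij}=p_{ij}\cdot y$, where $G(y)^q$ does not exceed its mean on $\mathcal E(i,j)\cap B_1$. ∎

### 4.2. Decay of the excess

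**Proposition 4.2.** *Let $\alpha<\alpha_n$. If $\mathcal E$ is $\Lambda$-minimizing with labels in $I$ in $B_{x,r}$, and $\mathbf e(x,r)+\Lambda^2r^2$ is small enough, then*
$$\mathbf e(x,s)\le C\,(s/r)^{2\alpha}\big(\mathbf e(x,r)+\Lambda^2r^2\big)\qquad\forall s\le r.\tag{4.4}$$

*Proof.* It suffices to find $\lambda\in(0,1/16)$ and $\varepsilon>0$ such that
$$\mathbf e(x,r)\le\varepsilon^2,\quad\Lambda^2r^2\le\varepsilon^2\mathbf e(x,r)\qquad\Longrightarrow\qquad\mathbf e(x,\lambda r)\le\lambda^{2\alpha}\mathbf e(x,r).\tag{4.5}$$
Indeed, $\max\{\mathbf e(x,r),\lambda^{-n-1}\varepsilon^{-2}\Lambda^2r^2\}$ then decreases by the factor $\lambda^{2\alpha}$ when $r$ is replaced by $\lambda r$.

Fix $\lambda$ and suppose that no $\varepsilon$ works. After rescaling and rotating we have counterexamples $\mathcal E_k$ with $x=0$, $r=8$, a common optimal frame $p$, and
$$\varepsilon_k^2=\mathbf e(p,0,8)\to0,\qquad\Lambda_k/\varepsilon_k\to0.$$
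We pass to subsequences freely. The $\mathcal E_k$ converge to a translate $\mathcal K$ of $\mathcal K_p$.

*Step one: the blow-up.* Let $h_k=p_{ij}\cdot x-c^k_{ij}$ on $\mathcal E_k(i,j)$, with $c_{ij}^k$ as in (4.2). Over compact subsets of the open faces, the interfaces are graphs with mean curvature $o(\varepsilon_k)$. By (F3) and Schauder estimates, $h_k/\varepsilon_k$ converges there in $C^1$ to functions $v_{ij}$, and $w_k/\varepsilon_k\to-\nabla v$. By Fatou's lemma, $v_{ij}\in H^1(K_{ij}\cap B_1)$ and $\int_{B_1}|\nabla v|^2\le C$.

By (F2), the area of $\partial\mathcal E_k$ in a thin neighborhood of the singular set of $\mathcal K$ is small for large $k$. Since $q>2$, Hölder's inequality allows us to pass to the limit in integrals of $w_k/\varepsilon_k$ and of $h_kw_k/\varepsilon_k^2$ against functions in $C_c(B_1)$. In particular, dividing (2.3) by $\varepsilon_k$ gives the equation in Lemma 3.1(a).

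*Step two: compatibility.* Near a triple point in $K_{ijl}\cap B_1$, take a small cylinder $\{|x'|<\rho\}\times\omega$, where $\omega$ is a cube in $\mathbb R^{n-2}$. For large $k$ and each $y\in\omega$, the circle $\{|x'|=\rho\}\times\{y\}$ meets $\partial\mathcal E_k$ in exactly three points $x_{ij},x_{jl},x_{li}$. The circulation of $u_k=\sum_hp_h1_{E_{k,h}}$ along this circle is
$$\pm(p_{ij}\cdot x_{ij}+p_{jl}\cdot x_{jl}+p_{li}\cdot x_{li}).$$
By (2.2), $|\operatorname{curl}u_k|\le|w_k|\,\mathcal H^{n-1}\llcorner\partial\mathcal E_k$. By the Gauss–Green formula and the Cauchy–Schwarz inequality, the integral of the circulation over $\omega$ is at most $C\varepsilon_k\sqrt\rho$ in absolute value for large $k$. Therefore
$$\limsup_{k\to\infty}\Big|\int_\omega\Big(\frac{c^k_{ij}+c^k_{jl}+c^k_{li}}{\varepsilon_k}+(v_{ij}+v_{jl}+v_{li})(\rho,y)\Big)dy\Big|\le C\sqrt\rho.\tag{4.6}$$
So $c^k_{ij}+c^k_{jl}+c^k_{li}=O(\varepsilon_k)$ whenever $K_{ijl}$ meets $B_1$. We project $(c^k_{ij})$ onto the subspace where all these sums vanish. This changes $c^k_{ij}$ by $O(\varepsilon_k)$, and $v_{ij}$ by a constant. With the new constants, letting $\rho\to0$ in (4.6) shows that $v$ is compatible. Thus $v$ is a Jacobi field in $B_1$.

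*Step three: the excess does not concentrate.* Let $\sigma$ be the weak limit in $B_1$ of $\varepsilon_k^{-2}|w_k|^2\mathcal H^{n-1}\llcorner\partial\mathcal E_k$. It is carried by $\partial\mathcal K$, and on the open faces it equals $|\nabla v|^2\mathcal H^{n-1}$.

Let $z\in B_1$ be a point where exactly the chambers with labels in $J$ meet, with $\#J=m+1\ge3$. A prime will denote projection onto the span of $\{p_{ij}\}_{i,j\in J}$. For $i,j\in J$ we have $c^k_{ij}\to p_{ij}\cdot z$. By step two and (2.1), there are $z_k\to z$ with $c^k_{ij}=p_{ij}\cdot z_k$. Set $\xi_k=(x-z_k)'$, so that $\xi_k\cdot\nu=h_k+\xi_k\cdot w_k$ near $z$.

We test (2.3) with $X=\varphi\,\xi_k$, where $\varphi\ge0$ is supported near $z$. Since $\operatorname{div}\xi_k=m$ and
$$\nu\cdot w_k'=|\nu'|^2-\nu\cdot\bar p\le\tfrac12|w_k|^2,$$
we obtain
$$\frac{m-1}2\int\varphi|w_k|^2\le\frac32\int|\nabla\varphi||\xi_k||w_k|^2+\int h_k\,w_k\cdot\nabla\varphi+\Lambda_k\int\varphi\,|\xi_k\cdot\nu|.$$
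The last term is $O(\Lambda_k\varepsilon_k)=o(\varepsilon_k^2)$. After division by $\varepsilon_k^2$, the middle term tends to $-\int v\nabla v\cdot\nabla\varphi$. This equals $\int\varphi|\nabla v|^2$ by Lemma 3.1(c). Hence
$$\frac{m-1}2\int\varphi\,d\sigma\le\frac32\int|\nabla\varphi|\,|(x-z)'|\,d\sigma+\int\varphi|\nabla v|^2.$$
Replace $\varphi$ by $\varphi\,\chi(|(x-z)'|/\rho)$, where $\chi$ is a cutoff equal to $1$ near $0$, and let $\rho\to0$. The right side tends to zero by dominated convergence. As $m\ge2$, $\sigma$ does not charge $K_J$ near $z$. We conclude that $\sigma=|\nabla v|^2\mathcal H^{n-1}\llcorner\partial\mathcal K$.

*Step four.* Let $A$ be optimal for $D(0,8\lambda)$, and consider the frames $p^k=e^{-\varepsilon_kA}p$. By step three and Proposition 3.2,
$$\limsup_{k\to\infty}\varepsilon_k^{-2}\,\mathbf e(p^k,0,8\lambda)\le(8\lambda)^{1-n}\int_{B_{8\lambda}}|\nabla v-A\bar p|^2\le C\lambda^{2\alpha_n}.$$
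This is a contradiction if $\lambda$ was chosen with $C\lambda^{2\alpha_n}<\lambda^{2\alpha}$. ∎

### 4.3. Regular clusters and their potentials

Given $L\ge1$, we say that $\mathcal E$ is *$L$-regular* in an open set $\Omega$ if each $\nu_{ij}$ extends to a unit field on $S_{ij}\cap\Omega$ so that, for points of $\Omega$:

**(R1)** $|\nu_{ij}(x)-\nu_{ij}(y)|\le L|x-y|^\alpha$ and $|\nu_{ij}(x)\cdot(y-x)|\le L|x-y|^{1+\alpha}$ for $x,y\in S_{ij}$;

**(R2)** $\nu_{ij}=-\nu_{ji}$, and $\nu_{ij}+\nu_{jl}+\nu_{li}=0$ on $S_{ijl}$;

**(R3)** $\operatorname{dist}(x,S_J)\le L\max_{j\in J}\operatorname{dist}(x,E_j)$ whenever this maximum is at most $1/L$.

**Proposition 4.3.** *Let $\alpha<\alpha_n$. There are $\varepsilon_0$ and $L$ with the following property. If $\mathcal E$ is $\Lambda$-minimizing with labels in $I$ in $B_1$, and $\varepsilon=\mathbf e(p,0,1)^{1/2}+\Lambda\le\varepsilon_0$, then $\mathcal E$ is $L$-regular in $B_{1/100}$. In that ball (R1) holds with constant $L\varepsilon$, and $|\nu_{ij}-p_{ij}|\le L\varepsilon$.*

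*Proof.* By (4.4), $\mathbf e(x,r)\le C\varepsilon^2r^{2\alpha}$ for $x\in B_{1/2}$ and $r\le1/2$. If $\varepsilon_0$ is small, then (F2), (F3) and Lemma 2.1(b) give two consequences for $x\in B_{1/2}$ and $r\le1/4$.

- If $x\in S_{ij}$, then $\mathcal H^{n-1}(\mathcal E(i,j)\cap B_{x,r})\ge cr^{n-1}$.
- There is a translate $\mathcal K$ of a simplicial cone such that each point of $\overline{E_j}\cap B_{x,r}$ is within $r/(8C_1)$ of $K_j$, and vice versa.

Let $p(x,r)$ be an optimal frame in $B_{x,r}$. For $x\in S_{ij}$, the first property shows that $p_{ij}(x,r)$ converges as $r\to0$, with error $C\varepsilon r^\alpha$. The limit $\nu_{ij}(x)$ extends the normal and satisfies (R2). For the same reason, for any frame $\tilde p$,
$$|\nu_{ij}(x)-\tilde p_{ij}|\le C\big(\varepsilon r^\alpha+\mathbf e(\tilde p,x,r)^{1/2}\big).$$
Taking $\tilde p=p$ and $r=1/4$ gives $|\nu_{ij}-p_{ij}|\le C\varepsilon$. For $x,y\in S_{ij}\cap B_{1/100}$, take $r=|x-y|$ and $\tilde p=p(x,17r)$. Then $|\nu_{hl}-\tilde p_{hl}|\le C\varepsilon r^\alpha$ on $S_{hl}\cap B_{x,16r}$ for all $h,l$. This gives the first part of (R1). The second follows from (4.1), rescaled to $B_{x,16r}$.

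For (R3), let $t=\max_{j\in J}\operatorname{dist}(x,E_j)$ be small. The second property with $r=4C_1t$ and Lemma 2.1(a) give a point $x_1$ with $|x_1-x|\le\frac32C_1t$ and $\max_{j\in J}\operatorname{dist}(x_1,E_j)\le t/2$. Iterating, we converge to a point of $S_J$ within $3C_1t$ of $x$. ∎

**Lemma 4.4.** *Let $\mathcal E$ be $L$-regular in $\Omega'=U_{1/L}(\Omega)$, and let $s\in(0,1]$. Let $W_{ij}=-W_{ji}$ be jets on $S_{ij}\cap\Omega'$ with $\|W_{ij}\|_s\le M$ and $W_{ij}+W_{jl}+W_{li}=0$ on $S_{ijl}\cap\Omega'$. Then there are $h_i\in C^{1,\alpha}(\mathbb R^n)$ with $\|h_i\|_s\le C(L)M$ such that $h_j-h_i$ has the jet $W_{ij}$ on $S_{ij}\cap\Omega$.*

*Proof.* Let $\Omega_j=U_{2^{-j}/L}(\Omega)$ and $h_0=0$. Suppose $h_0,\dots,h_{j-1}$ have the required property in $\Omega_{j-1}$. On $S_{ij}\cap\Omega_{j-1}$, $i<j$, consider the jet $(h_i,\nabla h_i)+W_{ij}$. Two of these jets agree where both are defined, by the relation between the $W_{ij}$.

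If $x\in S_{ij}\cap\Omega_j$, $y\in S_{lj}\cap\Omega_j$ and $|x-y|\le c(L)$, then (R3) gives $z\in S_{ilj}\cap\Omega_{j-1}$ with $|z-x|\le L|x-y|$. Whitney's inequalities for the pair $x,y$ follow from those for $x,z$ and $z,y$. For $|x-y|>c(L)$ they follow from the sup bounds. So the combined jet on $\bigcup_{i<j}S_{ij}\cap\Omega_j$ has norm at most $C(L)M$, and we let $h_j$ be its extension. ∎

Functions $\phi_0,\dots,\phi_N$ are *potentials* for $\mathcal E$ if $\phi_{ij}=\phi_j-\phi_i$ has the jet $(0,\nu_{ij})$ on $S_{ij}$. By Lemma 4.4, a cluster which is $L$-regular in $\mathbb R^n$ has potentials with $\|\phi_i\|_1\le C(L)$.

**Lemma 4.5** (Charts). *Let $\mathcal E$ be $L$-regular in $\mathbb R^n$, with potentials satisfying $\|\phi_i\|_1\le L$, and let $R\ge2$. There are $\rho,C>0$, depending also on $L$ and $R$, with the following property. For every $x$ there are a radius $r\in[\rho,C\rho]$, a frame $p$ indexed by some $I$, and a map $\Phi$ on $B_{x,Rr}$ vanishing at a point of $B_{x,r}$, such that in $B_{x,Rr}$*
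$$\mathcal E=\Phi^{-1}(\mathcal K_p),\qquad p_{ij}\cdot\Phi=\phi_{ij}\ \ (i,j\in I),\qquad\|\nabla\Phi-\mathrm{Id}\|\le\tfrac1{10},\qquad[\nabla\Phi]_{C^{0,\alpha}}\le C.$$
*In particular,*
$$x\in E_i,\quad j\ne i,\quad\operatorname{dist}(x,E_j)<\rho\qquad\Longrightarrow\qquad\phi_{ij}(x)<0.\tag{4.7}$$

*Proof.* By the pigeonhole principle there is $r\in[\rho,C\rho]$ such that the same set $I$ of chambers meets $B_{x,r/L}$ and $B_{x,2Rr}$. By (R3) there is $o\in B_{x,r}$ in the closure of all of them. By (R2) there is a frame with $p_{ij}=\nu_{ij}(o)$. Set
$$\Phi(y)=y-o+2\sum_{i\in I}\big(\phi_i(y)-p_i\cdot(y-o)\big)\,p_i.\tag{4.8}$$
Then $\Phi(o)=0$, $\nabla\Phi(o)=\mathrm{Id}$, and $p_{ij}\cdot\Phi=\phi_{ij}$ by (2.1). For small $\rho$ the bounds on $\nabla\Phi$ hold in $B_{x,2Rr}$, whose image contains a ball containing $\Phi(B_{x,Rr})$. There the interfaces of $\Phi(\mathcal E)$ have normals $p_{ij}$. By Lemma 2.1(b), $\Phi(\mathcal E)$ is a translate of $\mathcal K_p$. All its chambers meet at $0$, so it is $\mathcal K_p$. ∎

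**Remark 4.6.** Let $n=2$, and suppose we have charts with exponent $1/2$. Then nearby points $x,y\in S_{ij}$ are joined by an arc of $S_{ij}$ of length at most $2|x-y|$. By (F4) this arc has curvature at most $\Lambda$. So (R1) holds for nearby points with $\alpha=1$ and constant $C\Lambda$. The case $\alpha=1$ of the proofs below follows by first running them with $\alpha=1/2$ and then using this observation.

*Proof of Theorem 1.3.* It suffices to consider $\Lambda_k$-minimizers $\mathcal E_k\to\mathcal K_p$ with $\Lambda_k\to0$. By (F2), for large $k$ they have labels in $I$ in $B_{1/2}$, and their excess there tends to zero. By Proposition 4.3 they are $L$-regular in a fixed ball, and (R3) gives points $o_k\in S_I(\mathcal E_k)$ with $o_k\to0$.

The jets $(-p_{ij}\cdot(x-o_k),\,\nu_{ij}-p_{ij})$ satisfy the hypotheses of Lemma 4.4 with $s=1$ and $M\to0$. Let $h_i$ be the resulting functions. Then $\phi_i=p_i\cdot(x-o_k)+h_i$ are potentials in a smaller fixed ball, and the maps (4.8) satisfy $\|\Phi_k-\mathrm{Id}\|_{C^{1,\alpha}(\mathbb R^n)}\to0$. As in Lemma 4.5, $\mathcal E_k=\Phi_k^{-1}(\mathcal K_p)$ in a fixed ball $B_\kappa$. ∎

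## 5. Proof of the improved convergence theorem

We find nearby potentials for the two clusters and then match them by the implicit function theorem. We assume $\delta>0$ and set $s=\delta^{1/(n+\alpha)}$, so that (1.1) amounts to $\|g-\mathrm{Id}\|_s\le C$.

*Proof of Theorem 1.1.* *Step one: both clusters are $L$-regular in $\mathbb R^n$, with $L$ independent of $\mathcal F$.*

Let $n\ge4$. Each $x\in\partial\mathcal E$ is the center of arbitrarily small balls in which the rescaled cluster is as close as we wish to a simplicial cone. For small $\delta$ the same holds for $\mathcal F$, so Proposition 4.3 applies to both clusters by (F2). Finitely many of the resulting balls cover a neighborhood of $\partial\mathcal E$. By (F1), $\partial\mathcal F$ lies well inside this neighborhood when $\delta_0$ is small. The claim follows.

Let $n\le3$. We show that there is $r=r(N,\Lambda,r_0,\alpha)$ such that Proposition 4.3 applies, after rescaling, to every $(\Lambda,r_0)$-minimizer in every ball of radius $r$. Otherwise, rescaled counterexamples with $r\to0$ subconverge to a cluster $\mathcal G$ which is $0$-minimizing in all of $\mathbb R^n$. By (F1) and (F5), a blow-down of $\mathcal G$ is a simplicial cone. Hence $\mathcal G$ has the same labels as this cone, and $\mathbf e(0,R_k)\to0$ for some $R_k\to\infty$. By (4.4), $\mathbf e(0,2)=0$. By (F2), Proposition 4.3 then applies to the counterexamples, which is absurd. (Entire Almgren-minimal sets in $\mathbb R^3$ are classified in [CaL].)

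From now on constants depend also on $L$, $\Lambda$ and $r_0$. By (F1), $E_i$ and $F_i$ are within Hausdorff distance $C\delta^{1/n}\le Cs$. By (R3), so are $S_J(\mathcal E)$ and $S_J(\mathcal F)$.

*Step two: nearby potentials.* Let $\psi_i$ be potentials for $\mathcal F$ with $\|\psi_i\|_1\le C$. We claim that
$$|\psi_{ij}|\le Cs^{1+\alpha},\qquad|\nabla\psi_{ij}-\nu_{ij}|\le Cs^\alpha\qquad\text{on }S_{ij}(\mathcal E),\tag{5.1}$$
where $\nu_{ij}$ is the normal of $\mathcal E$. Step one already gives $|\psi_{ij}|\le Cs$ and $|\nabla\psi_{ij}|=1+O(s^\alpha)$ there.

Take a chart $\Phi$ for $\mathcal E$ at $x\in S_{ij}(\mathcal E)$, and let $h=\psi_{ij}\circ\Phi^{-1}$. By (4.7) for $\mathcal F$, in a ball $B$ of fixed radius around $\Phi(x)$,
$$|B\cap K_i\cap\{h>0\}|+|B\cap K_j\cap\{h<0\}|\le C\delta.\tag{5.2}$$
For $z\in K_{ij}$ and $t>0$ we have $z-tp_{ij}\in K_i$ and $z+tp_{ij}\in K_j$. At these points $h$ has the sign of $h(z)$ as long as $t<|h(z)|/C$. So (5.2) gives $\int|h|\le C\delta$ on the part of $K_{ij}$ in the concentric ball of half the radius.

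Consequently, on $K_{ij}\cap B_{\Phi(x),s}$, the mean of the absolute value of the first-order Taylor polynomial of $h$ at $\Phi(x)$ is at most
$$C\delta s^{1-n}+Cs^{1+\alpha}=Cs^{1+\alpha}.$$
This set contains an $(n-1)$-dimensional ball of radius $cs$. Hence $|\psi_{ij}(x)|\le Cs^{1+\alpha}$, and the tangential gradient of $\psi_{ij}$ at $x$ is $O(s^\alpha)$. Therefore $\nabla\psi_{ij}(x)=\pm\nu_{ij}(x)+O(s^\alpha)$. The minus sign would make $h$ positive on a ball of fixed radius in $K_i$, against (5.2). This proves (5.1).

Apply Lemma 4.4 on $\mathcal E$ to the jets $(\psi_{ij},\nabla\psi_{ij}-\nu_{ij})$, and subtract the resulting functions from the $\psi_i$. We obtain potentials $\phi_i$ for $\mathcal E$ with
$$\|\phi_i-\psi_i\|_s\le C.\tag{5.3}$$
From now on the charts of $\mathcal E$ are those built from these potentials.

*Step three: the diffeomorphism.* Let $\ell>0$ be a small constant. By Lemma 4.5 and (2.1), for each $y$ there is a linear map $\Xi_y:\mathbb R^{N+1}\to\mathbb R^n$, of norm at most $C$, with $\nabla\phi_{ij}(y)\cdot\Xi_yb=b_j-b_i$ whenever $E_i$ and $E_j$ meet $B_{y,\rho}$. Gluing these maps by a partition of unity at scale $\ell$ gives a smooth field $\Xi(x)$.

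Let $\chi_i$ be smooth cutoffs at scale $\ell$, equal to $1$ on $U_\ell(E_i)$ and supported in $U_{2\ell}(E_i)$. For $|b|\le\ell$ set
$$R_i(x,b)=b_i-\psi_i\big(x+\Xi(x)b\big)+\phi_i(x),\qquad T_i=\frac{\chi_i}{\sum_h\chi_h}\sum_j\chi_j\,(R_i-R_j).$$
Where $\chi_i\chi_j\ne0$ we have $|\partial_b(R_i-R_j)|\le C(\ell^\alpha+s^\alpha)$, with $C$ independent of $\ell$. We fix $\ell$, and then $\delta_0$, so that $\|\partial_bT\|\le1/2$.

By (5.3), $|T(x,0)|\le Cs^{1+\alpha}$. So $T(x,\cdot)$ has a unique fixed point $b(x)$, and $|b|\le Cs^{1+\alpha}$. The implicit function theorem gives $\|b\|_{C^{1,\alpha}}\le C$. By interpolation, $g=\mathrm{Id}+\Xi b$ satisfies $\|g-\mathrm{Id}\|_s\le C$. In particular $g$ is a diffeomorphism of $\mathbb R^n$.

Where $\chi_i=\chi_j=1$, the fixed point equation gives $b_j-b_i=R_j-R_i$, that is,
$$\psi_{ij}\circ g=\phi_{ij}\qquad\text{on }U_\ell(E_i)\cap U_\ell(E_j).\tag{5.4}$$
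Suppose $x\in E_i$ and $g(x)\in F_j$ with $j\neq i$. Then $x$ is within $Cs$ of $E_j$, and $g(x)$ is within $Cs$ of $F_i$. So (4.7) gives $\phi_{ij}(x)<0<\psi_{ij}(g(x))$, against (5.4). Hence $g(E_i)=F_i$ for every $i$. ∎

*Proof of Theorem 1.2.* We define $f$ on $S_J=S_J(\mathcal E)$ by descending induction on $\#J$. Suppose it has been defined, with the required properties, on $\operatorname{bd}S_J$. Fix $i\in J$. In a chart, $S_J$ is the set $\{t_l\ge0,\ l\in I\setminus J\}$ inside the linear space $\{z:p_{ij}\cdot z=0,\ j\in J\}$. Here $t_l=-p_{il}\cdot z$, and we complete the $t_l$ to linear coordinates on this space.

*Step one: extension of the boundary displacement.* Let $P_l$ denote composition with the projection that sets $t_l=0$. If $R=R(n)$ is large in Lemma 4.5, these projections keep the image of $S_J\cap B_{x,r}$ inside the chart. The operator $1-\prod_l(1-P_l)$ extends $f-\mathrm{Id}$ from $\operatorname{bd}S_J$ to $S_J$. Each term of its expansion involves $f-\mathrm{Id}$ on a single stratum $S_{J'}$ with $J'\supsetneq J$.

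Glue these extensions by a partition of unity. Then multiply by a cutoff at scale $\mu$, equal to $1$ on $\operatorname{bd}S_J$ and supported in $U_\mu(\operatorname{bd}S_J)$. Since $\mu\ge s$, the resulting field $Y$ satisfies
$$\|Y\|_s\le C,\qquad\|Y\|_{C^1(S_J)}\le\frac C\mu\max_{J'\supsetneq J}\|f-\mathrm{Id}\|_{C^1(S_{J'})}.$$
If $\operatorname{bd}S_J=\emptyset$, then $Y=0$.

*Step two: definition of $f$.* For $x\in S_J$ we set $f(x)=x+\xi$, where
$$\pi_J(x)\big(\xi-Y(x)\big)=0,\qquad\psi_{ij}(x+\xi)=0\quad\forall j\in J\setminus\{i\}.$$
The kernel of $\pi_J(x)$ is uniformly transversal to $S_J$. By (5.1), this system has a uniformly invertible differential in $\xi$, and its residual at $\xi=0$ is $O(s^{1+\alpha})$. It thus has a unique small solution, and $\|\xi\|_s\le C$ as in the previous proof. By uniqueness, $f$ extends the map already defined on $\operatorname{bd}S_J$. The two assertions about $\pi_J(f-\mathrm{Id})=\pi_JY$ follow from step one.

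*Step three: $f$ maps $S_J$ bijectively onto $S_J(\mathcal F)$.* We show that $g^{-1}\circ f$ is a bijection of $S_J$. In a chart, (5.4) shows that this map has the form $z\mapsto z+\zeta(z)$, with values in the linear span of $S_J$. The map $\zeta$ is small in $C^1$, which gives injectivity. By induction $t_l(\zeta)=0$ on $\{t_l=0\}$. Hence $|t_l(\zeta(z))|\le t_l(z)/2$, and $S_J$ is mapped into itself.

Given $y\in S_J$, solve $z+\zeta(z^+)=y$ by the contraction principle, where $z^+$ is obtained by replacing each $t_l$ with its positive part. If $t_l(z)<0$, then $t_l(y)=t_l(z)<0$, which is impossible. So $z=z^+\in S_J$, and the map is onto. ∎

## 6. Non-simplicial cones

In sections 6.1 and 6.2, $\mathcal K$ is a minimizing cone which is not a simplicial cone and is not translation invariant in any direction. Thus $n\ge4$. We set $\Theta=\theta(\mathcal K,0)$ and $\Gamma=\partial\mathcal K\cap\mathbb S^{n-1}$. We first find a variation that decreases the area of $\Gamma$ as seen from every point near the origin, and then use it as a boundary datum.

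### 6.1. Instability of the link

The link $\Gamma$ is stationary in the sphere. Its second variation is therefore a quadratic form $Q$ on smooth vector fields tangent to the sphere. For $a\in\mathbb R^n$ let $a^\top=a-(a\cdot x)x$.

**Proposition 6.1.** *There is a smooth field $X$ on $\mathbb S^{n-1}$ such that $(t,a)\mapsto Q(tX-a^\top)$ is negative definite on $\mathbb R\times\mathbb R^n$.*

*Proof.* *Step one.* The first variation of any hypersurface $\Gamma'$ of the sphere along $a^\top$ is $-(n-2)\int_{\Gamma'}a\cdot x$. Differentiating along the flow of $X$ and using stationarity gives $Q(X,a^\top)=-(n-2)\int_\Gamma(X\cdot\nu)(a\cdot\nu)$. So the fields $a^\top$ lie in the kernel of $Q^0(X)=Q(X)+(n-2)\int_\Gamma(X\cdot\nu)^2$, and
$$Q(tX-a^\top)=t^2Q^0(X)-(n-2)\int_\Gamma\big((tX-a)\cdot\nu\big)^2.\tag{6.1}$$
By assumption, $a\cdot\nu\not\equiv0$ when $a\ne0$.

*Step two.* Let $Z$ be the set of points of $\Gamma$ at which $\mathcal K$ has no simplicial tangent cone of order one or two. It is closed by Theorem 1.3. By dimension reduction [Wh], (F5) and Theorem 1.3, it is the union of a compact set of dimension at most $n-5$ and an $(n-4)$-dimensional $C^1$-manifold.

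Cover the first set by balls with $\sum r_k^{n-4}$ small, and use a logarithmic cutoff around the rest of the manifold. By (F1) we obtain $\eta_k\in C^\infty_c(\mathbb S^{n-1}\setminus Z;[0,1])$ with $\eta_k\to1$ a.e. on $\Gamma$ and $\int_\Gamma|\nabla\eta_k|^2\to0$.

Away from $Z$, the interfaces $\Gamma_{ij}$ are $C^{1,\alpha}$ minimal hypersurfaces meeting in threes at $120^\circ$. They are therefore smooth up to the junctions [KNS]. For $X$ supported away from $Z$ and $v=X\cdot\nu$, the second variation formula [HMRR, MN2] reads
$$Q^0(X)=\sum_{i<j}\Big(\int_{\Gamma_{ij}}\big(|\nabla v|^2-|\mathrm{II}|^2v^2\big)-\int_{\partial\Gamma_{ij}}q_{ij}v^2\Big),\qquad q_{ij}=\frac{\kappa_{il}+\kappa_{jl}}{\sqrt3}.$$
Here $\mathrm{II}$ is the second fundamental form, and $\kappa_{ij}=-\kappa_{ji}$ is its value on the conormal of $\Gamma_{ij}$. In particular $q_{ij}+q_{jl}+q_{li}=0$.

For each label $h$ there is a smooth field $\xi_h$ on $\mathbb S^{n-1}\setminus Z$ with $\xi_h\cdot\nu_{ij}=\delta_{hj}-\delta_{hi}$ on $\Gamma_{ij}$, as in [MN1]. By a partition of unity it suffices to construct it near a junction. Choose coordinates in which two sheets lie in $\{y_1=0\}$ and $\{y_2=0\}$, and meet the conditions on these two. The error on the third sheet vanishes at the junction, so a smooth multiple of $y_1\partial_{y_1}$ removes it.

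On each interface $\sum_h(\xi_h\cdot\nu)^2=2$. So the junction terms cancel when we sum over $h$:
$$\sum_hQ^0(\eta_k\xi_h)=2\int_\Gamma\big(|\nabla\eta_k|^2-\eta_k^2|\mathrm{II}|^2\big).$$
If $\mathrm{II}\not\equiv0$, then some $X=\eta_k\xi_h$ has $Q^0(X)<0$, and we conclude by (6.1). If $\mathrm{II}\equiv0$, then $Q^0(\eta_k\xi_h)\to0$ for each $h$. By (6.1), $X=\eta_k\xi_h$ works for large $k$, unless $\xi_h\cdot\nu=a_h\cdot\nu$ for a constant vector $a_h$.

*Step three.* It remains to exclude the case in which $\mathrm{II}\equiv0$ and there are vectors $a_h$ with
$$a_h\cdot\nu_{ij}=\delta_{hj}-\delta_{hi}\qquad\text{on }\mathcal K(i,j),\text{ for all }h,i,j.\tag{6.2}$$
Then $a_i\cdot\nu_{K_i}=-1$, so each nonempty $K_i$ is the epigraph of a Lipschitz function in the direction $a_i$. Off the cone over $Z$, $K_i$ is locally a half-space or a $120^\circ$ wedge. So the function is locally convex outside a closed $\mathcal H^{n-2}$-null subset of $\mathbb R^{n-1}$. Almost every line in a given direction misses this subset, and therefore $K_i$ is convex.

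It follows that each $\nu_{ij}$ is constant, and that $K_i$ is the intersection of the half-spaces $\{\nu_{ij}\cdot x<0\}$ over its neighbors $j$. By (6.2) these normals are linearly independent. So any two facets of $K_i$, say those shared with $K_j$ and $K_l$, meet in an $(n-2)$-dimensional face. This face contains a triple point. Hence $K_j$ and $K_l$ are neighbors and $\nu_{jl}=\nu_{il}-\nu_{ij}$.

The adjacency graph is connected, so it is complete, and the $\nu_{ij}$ are the edges of a frame $p$. Thus $\mathcal K=\mathcal K_p$, a contradiction. ∎

### 6.2. Lowering the density

**Proposition 6.2.** *There is $a_0>0$ with the following properties.*

*(a) There are $0$-minimizing clusters in $B_1$ which converge to $\mathcal K$ and have density less than $\Theta$ at every point of $B_{a_0}$.*

*(b) Let $\mathcal E$ be a bounded $(\Lambda,r_0)$-minimizing cluster equal to $\mathcal K$ in $B_3$. Then, for some $\Lambda'$ and $r_0'$, there are bounded $(\Lambda',r_0')$-minimizing clusters which converge to $\mathcal E$ in $L^1$ and have density less than $\Theta$ at every point of $B_{a_0}$.*

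*Proof.* *Step one.* Suppose some $\mathcal G\ne\mathcal K$ agrees with $\mathcal K$ outside $B_1$ and has $P(\mathcal G;B_2)\le P(\mathcal K;B_2)$. Then $\mathcal G$ is $0$-minimizing in $\mathbb R^n$. By (F5), $\theta(\mathcal G,a)\le\Theta$ for all $a$, with equality only if $\mathcal G=a+\mathcal K$.

In that case scaling gives $\lambda a+\mathcal K=\mathcal K$ outside $B_\lambda$ for all $\lambda>0$. This forces $a=0$ and $\mathcal G=\mathcal K$. So equality never occurs, and the dilations $\mathcal G/k$ prove (a). Inserting them into $\mathcal E$ proves (b). From now on we assume that no such $\mathcal G$ exists.

*Step two: proof of (a).* Let $X$ be as in Proposition 6.1. Let $\mathcal K_t$ be the image of $\mathcal K$ under the flow of $\chi(|x|)X(x/|x|)$, where $\chi\in C_c^\infty(0,2)$ and $\chi(1)=1$. Let $\mathcal G_t$ minimize $P(\cdot\,;B_2)$ among clusters equal to $\mathcal K_t$ outside $B_1$. By lower semicontinuity and step one, $\mathcal G_t\to\mathcal K$ as $t\to0$.

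For $a\in B_1$, let $\mathcal C$ be the cone with vertex $a$ over the trace of $\mathcal K_t$ on $\mathbb S^{n-1}$. The map $x\mapsto(x-a)/|x-a|$ equals $x-a^\top+O(|a|^2)$ on the sphere. Hence, for some $a_0\le1/16$ and $c>0$,
$$\theta(\mathcal C,a)=\Theta+\frac{Q(tX-a^\top)}{2(n-1)}+o(t^2+|a|^2)\le\Theta-ct^2\qquad\text{if }|t|,|a|\le a_0.$$

Let $\mathcal G'$ equal $\mathcal G_t$ in $B_1$ and $\mathcal C$ outside. It has the same outer trace on the sphere as $\mathcal G_t$, so it minimizes perimeter among clusters equal to $\mathcal C$ outside $B_1$. Replacing $\mathcal G'$ in $B_{a,r}$ by the cone over its trace on $\partial B_{a,r}$ yields such a competitor, because each ray from $a$ leaves $B_1$ once.

With $m(r)=P(\mathcal G';B_{a,r})$, this comparison gives $m(r)\le r\,m'(r)/(n-1)$ for a.e. $r>0$. So $r^{1-n}m(r)$ is nondecreasing, and its limit at infinity is $\theta(\mathcal C,a)$. Therefore
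$$r^{1-n}P(\mathcal G_t;B_{a,r})\le\Theta-ct^2\qquad\text{for }|a|\le a_0,\ r\le\tfrac12.\tag{6.3}$$

*Step three: proof of (b).* There is $\Lambda_1$ such that
$$P(\mathcal E)\le P(\mathcal F)+\Lambda_1\,\mathrm d_{\mathbb R^n\setminus B_2}(\mathcal E,\mathcal F)\qquad\text{for every cluster }\mathcal F.\tag{6.4}$$
To see this, cut $\mathbb R^n$ into a ball $B_r$, with $r\in(2,3)$, and the parts outside $B_r$ of the cubes of a fine grid. Compare $\mathcal E$ with the cluster that equals $\mathcal F$ in one piece and $\mathcal E$ elsewhere, using that $\mathcal E$ is $0$-minimizing in $B_3$. Summing over the pieces, and averaging over $r$ and over translations of the grid, gives (6.4).

Let $\mathcal E_t$ equal $\mathcal G_t$ in $B_2$ and $\mathcal E$ outside. Since $\mathcal K$ is stationary, $P(\mathcal E_t)\le P(\mathcal E)+Ct^2$. Set $\Omega=\mathbb R^n\setminus B_{1/8}$, fix $M>\Lambda_1$, and let $\mathcal F_t$ minimize
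$$P(\mathcal F)+M\,\mathrm d_\Omega(\mathcal F,\mathcal E_t).$$
Such a cluster exists by the direct method. It is $M$-minimizing in every ball, and it is bounded by (F1). Comparing it with $\mathcal E_t$ and using (6.4), we find
$$\mathrm d_\Omega(\mathcal F_t,\mathcal E_t)\le\frac{Ct^2}{M-\Lambda_1},$$
with $C$ independent of $M$. By lower semicontinuity and step one, $\mathcal F_t\to\mathcal E$.

Given $|a|\le a_0$, choose a generic $r\in(1/4,1/2)$ for which $\mathcal F_t$ and $\mathcal G_t$ differ on a subset of $\partial B_{a,r}$ of area $\beta\le Ct^2/(M-\Lambda_1)$. Replacing $\mathcal F_t$ by $\mathcal G_t$ in $B_{a,r}$ does not increase the penalty, so
$$P(\mathcal F_t;B_{a,r})\le P(\mathcal G_t;B_{a,r})+\beta.$$
As $\mathcal G_t$ is $0$-minimizing, no compact modification in $B_{a,r}$ lowers the perimeter of $\mathcal F_t$ by more than $2\beta$. Comparison with cones then shows that $\rho^{1-n}P(\mathcal F_t;B_{a,\rho})+C\beta\rho$ is nondecreasing on $[1/16,r]$. In $B_{a,1/16}$ the cluster $\mathcal F_t$ is $0$-minimizing. By (F5) and (6.3),
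$$\theta(\mathcal F_t,a)\le\Theta-ct^2+\frac{Ct^2}{M-\Lambda_1}.$$
This is less than $\Theta$ for $t\ne0$ once $M$ is large. ∎

### 6.3. Proofs of Theorems 1.4 and 1.5

*Proof of Theorem 1.4.* Theorem 1.3 shows that (i) implies (ii).

Assume (ii), and let $x_k=g_k(0)$ and $A_k=\nabla g_k(0)$. The tangent cone to $\mathcal E_k$ at $x_k$ is $A_k\mathcal K$, which is therefore stationary. The function
$$F(A)=\int_{\partial(A\mathcal K)}e^{-|x|^2}=\int_{\partial\mathcal K}e^{-|Ax|^2}\,|(\operatorname{cof}A)\nu|$$
is a fixed multiple of $\theta(A\mathcal K,0)$, and it is real analytic near $\mathrm{Id}$. Testing stationarity with the fields $e^{-|x|^2}Bx$ shows that $\nabla F(A_k)=0$. By Łojasiewicz's gradient inequality, $F(A_k)=F(\mathrm{Id})$ for large $k$. This gives (iii).

If (i) fails, write $\mathcal K=\mathcal K_0\times\mathbb R^l$ with $l$ maximal. Then $\mathcal K_0$ is a minimizing cone to which Proposition 6.2(a) applies. By slicing, the products of the resulting clusters with $\mathbb R^l$ are $0$-minimizing in $B_1$. They violate (iii). ∎

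*Proof of Theorem 1.5.* Let $\mathcal K$ be the cone whose $2n$ chambers are the sets where one of $\pm x_1,\dots,\pm x_n$ is largest. Its boundary is the cone over the $(n-2)$-skeleton of a cube. Brakke [Br] proved that for $n\ge4$ it has least area among partitions separating the facets of the cube. Merging chambers does not increase perimeter, so extra labels do not help a competitor, and $\mathcal K$ is a minimizing cone. It is not a simplicial cone, since $2n>n+1$, and it is not invariant in any direction.

*Step one: the cluster.* Let $\mathcal E$ consist of the sets where one of the $2n+1$ functions
$$|x|^2-1,\qquad\pm2x_1,\ \dots,\ \pm2x_n$$
is largest. It is bounded, its interfaces are flat or spherical, and it equals $\mathcal K$ in $B_1$. We check that it is almost-minimizing.

After division by $1+|x|^2$, these functions are, up to sign, the coordinates of the inverse stereographic projection onto $\mathbb S^n$. Near $x\ne0$ at most one function from each pair $\pm2x_i$ is largest. After reflections, $\mathcal E$ thus corresponds near $x$ to the partition of $\mathbb S^n$ according to the largest coordinate. Stereographic projection from either point $\pm(1,\dots,1)/\sqrt{n+1}$ turns this partition into a simplicial cone. So $\mathcal E=\Psi^{-1}(\mathcal K_p)$ near $x$, with $\Psi$ conformal.

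Let $O$ be the orthogonal part of $\nabla\Psi$. Set $\xi_i=O^Tp_i$ for $i\in I$, and $\xi_i=0$ for the other labels. These fields are smooth, $|\xi_j-\xi_i|\le1$, and $\xi_j-\xi_i=\nu_{ij}$ on $\mathcal E(i,j)$. By the divergence theorem, $\mathcal E$ is $\Lambda$-minimizing near $x$ for some $\Lambda$. By compactness it is $(\Lambda,r_0)$-minimizing. After a dilation, Proposition 6.2(b) provides the sequence $\mathcal E_k$.

*Step two.* Suppose the maps $f_k$ exist. The tangent cone to $\partial\mathcal E_k$ at $f_k(0)$ is then the union of the images of the faces $K_{ij}$ under linear maps close to the identity. It is stationary, so its faces meet in threes at $120^\circ$. Their unit normals therefore sum to zero around each triangle of the cross-polytope dual to $\mathcal K$. The boundary of the cross-polytope is simply connected, so the normals have the form $p_j-p_i$. Here $p_{\pm1},\dots,p_{\pm n}$ are points close to $\pm e_1/\sqrt2,\dots,\pm e_n/\sqrt2$, with $|p_i-p_j|=1$ for $j\ne\pm i$.

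Each $p_j$ with $j\ne\pm i$ lies on the hyperplane bisecting the diagonal $[p_{-i},p_i]$. So the $n$ diagonals are mutually orthogonal and share their midpoint. Their lengths satisfy $d_i^2+d_j^2=4$ for $i\ne j$, and are therefore equal. The tangent cone is thus congruent to $\partial\mathcal K$, and $\theta(\mathcal E_k,f_k(0))=\Theta$. Since $f_k(0)\to0$, this contradicts Proposition 6.2(b). ∎
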